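# Counterexamples to the Dunfield–Friedl–Jackson genus conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dunfield, Friedl and Jackson conjectured that the hyperbolic torsion polynomial of a hyperbolic knot of genus $g$ in $S^3$ has degree $4g-2$. We disprove this. For every $g\ge 6$ there are infinitely many hyperbolic knots of genus $g$ for which the degree is at most $4g-2-4\lfloor g/6\rfloor$. The same bound holds on the whole canonical curve of the character variety, and composing the holonomy with a fixed representation of $SL_2(\mathbb C)$ does not repair the conjecture. We also disprove the conjecture of Agol and Dunfield that every taut sutured manifold is a homology product for some $SL_2(\mathbb C)$-representation.

## 1. Introduction

Let $K\subset S^3$ be a nontrivial knot of genus $g$, with exterior $X$ and group $\pi$. The twisted Alexander polynomial of a representation $\alpha\colon\pi\to GL_d(\mathbb C)$ satisfies
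$$\deg\Delta_{K,\alpha}\le d\,(2g-1)$$
by [FK1]. Friedl and Vidussi [FV] proved that equality holds for some $\alpha$, with no control on $d$. The question is whether the two-dimensional representations supplied by geometry already give equality.

Kim and Morifuji [KM] proved that every 2-bridge knot has a curve of $SL_2(\mathbb C)$-characters on which the degree is generically $4g-2$. A hyperbolic knot has a preferred curve of characters: the *canonical curve* $X_0$ through a lift $\rho_0$ of the holonomy. The polynomial $\mathcal T_K=\Delta_{K,\rho_0}$ is the *hyperbolic torsion polynomial*.

**Conjecture** (Dunfield–Friedl–Jackson [DFJ]; see [AD, Conjecture 1.1]). *Every hyperbolic knot in $S^3$ satisfies $\deg\mathcal T_K=4g-2$.*

They also made the weaker conjecture that the degree is $4g-2$ at a generic point of $X_0$ (Conjecture 1.13 in the arXiv version of [DFJ]).

The conjecture was verified numerically for all 313,209 hyperbolic knots with at most 15 crossings [DFJ]. It was proved for twist knots by Morifuji [Mo] and for further 2-bridge knots by Morifuji and Tran [MT]. The strongest result is due to Agol and Dunfield [AD]. They proved it for all libroid knots, a class that contains the fibered, 2-bridge and special arborescent knots.

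We show that both conjectures are false. Throughout, $\deg 0=-\infty$.

**Theorem A.** *For every $g\ge6$ there are infinitely many hyperbolic knots $K\subset S^3$ of genus $g$ with*
$$\deg\mathcal T_K\le 4g-2-4\lfloor g/6\rfloor .$$
*The same bound holds for $\deg\Delta_{K,\rho}$ whenever the character of $\rho$ lies on $X_0$.*

Theorem A follows from a result about representations of every dimension.

**Theorem B.** *Let $p$ be an odd prime, let $m,\ell\ge1$, and put*
$$g=mp(p-1)+\tfrac12(\ell-1)(p-1).$$
*There are infinitely many hyperbolic knots $K\subset S^3$ of genus $g$, invariant under a rotation $\tau$ of order $p$, with the following properties.*

1. *$K$ has two disjoint $\tau$-invariant Seifert surfaces of genus $g$ that meet the axis in $\ell$ and $\ell+2mp$ points.*
2. *If $\alpha\colon\pi\to GL_d(\mathbb C)$ has $\tau$-invariant character, and $r\in\{0,\dots,p-1\}$ is the residue of $d$ modulo $p$, then*
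$$\deg\Delta_{K,\alpha}\le d\,(2g-1)-2m\,r(p-r).$$

Numerical work in [DFJ] showed that the adjoint of the holonomy can fail to detect the genus. Theorem B rules out all such substitutes of bounded dimension at once.

**Corollary C.** *For all $n,m\ge1$ there is a hyperbolic knot $K\subset S^3$ such that*
$$\deg\Delta_{K,f\circ\rho_0}\le d\,\bigl(2(g(K)-m)-1\bigr)$$
*for every homomorphism $f\colon SL_2(\mathbb C)\to GL_d(\mathbb C)$ with $d\le n$.*

A sutured manifold $(M,R_+,R_-)$ is an *$\alpha$-homology product* if both inclusions $R_\pm\to M$ induce isomorphisms on homology twisted by $\alpha$. Agol and Dunfield conjectured that every taut sutured manifold is an $\alpha$-homology product for some $\alpha\colon\pi_1M\to SL_2(\mathbb C)$ [AD, Conjecture 1.4]. They proved this for books of $I$-bundles and for certain genus two handlebodies. A short independent argument disproves it.

**Theorem D.** *There is a taut sutured manifold that is not an $\alpha$-homology product for any $\alpha\colon\pi_1M\to SL_2(\mathbb C)$.*

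### The idea

Take $p=3$ and $m=\ell=1$, so that $g=6$. The rotation acts on the $\rho_0$-twisted first homology of each invariant Seifert surface of genus 6, a space of dimension 22. The dimensions of its eigenspaces depend on how often the surface meets the axis. They are $(8,7,7)$ for one intersection point and $(12,5,5)$ for seven. The twisted Alexander module is an equivariant quotient of both spaces, so its dimension is at most $8+5+5=18$.

The main work is to construct a hyperbolic knot in $S^3$ for which two such surfaces both have minimal genus.

### Scope

We give an existence proof, not knot diagrams. We make no claim about characters that are not $\tau$-invariant. We do not settle the companion conjecture of [DFJ] that $\mathcal T_K$ is monic only for fibered knots. The manifold in Theorem D is toroidal.

## 2. Conventions and quoted results

All manifolds and surfaces are orientable. A compact 3-manifold with nonempty boundary is *simple* if it is irreducible and $\partial$-irreducible, and every incompressible annulus or torus in it is $\partial$-parallel. The degree of a Laurent polynomial is its span, and the degree of a quotient is the difference of the degrees.

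We use the following standard results.

**(F1)** [KL, FK1] Let $\tilde X$ be the infinite cyclic cover of $X$ and $\mathcal V$ the local system of $\alpha$. The torsion $\Delta_{K,\alpha}\in\mathbb C(t)$ depends only on the semisimplification of $\alpha$. If it is nonzero, then $H_*(\tilde X;\mathcal V)$ is finite-dimensional and
$$\deg\Delta_{K,\alpha}=\dim H_1(\tilde X;\mathcal V)-\dim H_0(\tilde X;\mathcal V).$$
Some conventions replace $\alpha$ by its dual. This affects none of our statements.

**(F2)** [My, Theorem 1.1] In a compact connected 3-manifold with no sphere boundary components, any nonempty finite family of disjoint proper arcs is homotopic rel endpoints to one with simple exterior.

**(F3)** Let a finite group act smoothly, preserving orientation, on a compact irreducible 3-manifold with nonempty boundary. If the boundary is compressible, there is a compressing disc that is equal to or disjoint from each of its translates [MY]. If the boundary is incompressible, the characteristic submanifold can be chosen invariant [MS, §8].

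**(F4)** Up to isotopy, a simple manifold contains only finitely many incompressible, $\partial$-incompressible surfaces of given Euler characteristic whose components all have $\chi<0$ (Haken; see [JO] and [Ma, §6.3]). A simple manifold has finite mapping class group [Jo].

**(F5)** [Wa, Corollary 3.2] Let $\Sigma$ be a closed surface of positive genus. A connected incompressible surface in $\Sigma\times[0,1]$ with nonempty boundary contained in $\Sigma\times0$ is parallel into $\Sigma\times0$.

**(F6)** Consider a possibly punctured surface of genus at least two. An infinite subgroup of its mapping class group that preserves no essential multicurve contains a pseudo-Anosov class [Iv, Corollary 7.14]. If $h$ is pseudo-Anosov and $c$ is an essential curve, then the distance from $c$ to $h^j(c)$ in the curve graph tends to infinity [MM, Proposition 4.6].

**(F7)** (Thurston) A nontrivial knot that is neither a torus knot nor a satellite is hyperbolic [Th]. For a hyperbolic knot, the character of $\rho_0$ is a smooth point of the character variety, and the trace of a meridian is a local coordinate there [BP, Appendix B].

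## 3. A degree bound for periodic knots

Let $\tau$ be a rotation of $S^3$ of odd prime order $p$, with axis $A$. Let $K$ be an invariant knot disjoint from $A$, and choose its exterior $X$ invariant. An invariant surface $S$ is automatically transverse to $A$. Write $k(S)=|S\cap A|$.

**Proposition 1.** *Let $S,S'\subset X$ be disjoint invariant Seifert surfaces, both of genus $g$, with $k(S')\ge k(S)$. Let $\alpha\colon\pi\to GL_d(\mathbb C)$ have $\tau$-invariant character, and let $r\in\{0,\dots,p-1\}$ be the residue of $d$ modulo $p$. Then*
$$\deg\Delta_{K,\alpha}\le d(2g-1)-\bigl(k(S')-k(S)\bigr)\frac{r(p-r)}{p}.$$

The eigenspace decomposition used below is the one behind Murasugi's formula for periodic knots [Mu] and its twisted version [HLN]. Step 2 is an argument of [FK2] and [AD, §3]. The new point is to use different Seifert surfaces for different eigenspaces.

*Proof.* By (F1) we may assume that $\alpha$ is semisimple and that $\Delta_{K,\alpha}\neq0$. All homology has coefficients in $\mathcal V$.

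*Step 1: an action of $\mathbb Z/p$.* Put the base point on $A$, so that $\tau_*$ is an automorphism of $\pi$ with $\tau_*^p=1$. We claim there is a matrix $C$ with
$$\alpha(\tau_*\gamma)=C\alpha(\gamma)C^{-1}\quad(\gamma\in\pi),\qquad C^p=I.$$

Since $\alpha\circ\tau_*\cong\alpha$, the representation $\alpha$ is a direct sum of two kinds of summands: irreducible representations $\beta$ with $\beta\circ\tau_*\cong\beta$, and representations $\bigoplus_{i=0}^{p-1}\beta\circ\tau_*^i$. For the first kind, the $p$-th power of an intertwiner is scalar by Schur's lemma, and we rescale. For the second kind, we use the cyclic shift. This proves the claim.

The matrix $C$ lifts the action of $\mathbb Z/p=\langle\tau\rangle$ on $X$ to $\mathcal V$. For each $p$-th root of unity $\zeta$, let $n_\zeta$ be its multiplicity as an eigenvalue of $C$, so that $\sum n_\zeta=d$. Because $A$ is connected, parallel transport shows that $\tau$ has these same multiplicities on the fiber over every point of $A$.

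The surface $S\cup S'$ cuts $X$ into two invariant pieces. Choose a lift $Y\subset\tilde X$ of one of them, and take the lift of $\tau$ that preserves $Y$. Its $p$-th power is a deck transformation preserving $Y$, hence is the identity. The frontier of $Y$ consists of invariant lifts of $S$ and $S'$, which we denote by the same letters. So $\mathbb Z/p$ acts on $H_*(S)$, $H_*(S')$ and $H_*(\tilde X)$, and the inclusions induce equivariant maps.

*Step 2: the map $H_1(S)\to H_1(\tilde X)$ is onto, and $H_0(S)\to H_0(\tilde X)$ is an isomorphism.* The surface $S$ separates $\tilde X$ into two halves $\tilde X_\pm$. Since $H_*(\tilde X)$ is finite-dimensional, there is a compact connected $Z\subset\tilde X$ whose inclusion is onto on $H_1$ and an isomorphism on $H_0$. Deck transformations move $Z$ into either half. Hence both inclusions $\tilde X_\pm\to\tilde X$ are onto on $H_1$ and isomorphisms on $H_0$.

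The assertion now follows from the Mayer–Vietoris sequence of $\tilde X=\tilde X_+\cup_S\tilde X_-$. The same argument applies to $S'$.

*Step 3: counting.* Let a subscript $\zeta$ denote the $\zeta$-eigenspace of $\tau$, and put
$$\delta_\zeta=\dim H_1(\tilde X)_\zeta-\dim H_0(\tilde X)_\zeta .$$

Give $S$ an invariant cell structure in which the points of $S\cap A$ are vertices and all other cells are permuted freely. In the $\zeta$-eigenspace of the twisted chain complex, each free orbit of cells contributes dimension $d$, and each fixed vertex contributes $n_\zeta$. This eigenspace therefore has Euler characteristic
$$\frac dp\bigl(\chi(S)-k(S)\bigr)+k(S)\,n_\zeta .$$
Since $H_2(S)=0$, Step 2 gives
$$\delta_\zeta\le\frac{d(2g-1)}p+k(S)\Bigl(\frac dp-n_\zeta\Bigr).\tag{1}$$
The same inequality holds with $S'$ in place of $S$.

Let $J$ be a set of $r$ roots $\zeta$ with the largest values of $n_\zeta$. The $n_\zeta$ are $p$ integers with sum $d$, so
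$$\sum_{\zeta\in J}n_\zeta\ge r\bigl(\lfloor d/p\rfloor+1\bigr),\qquad\text{that is,}\qquad\sum_{\zeta\in J}\Bigl(n_\zeta-\frac dp\Bigr)\ge\frac{r(p-r)}p .$$
Apply (1) with $S'$ for $\zeta\in J$ and with $S$ for $\zeta\notin J$. Summing, and using $\sum_\zeta(d/p-n_\zeta)=0$, we obtain
$$\deg\Delta_{K,\alpha}=\sum_\zeta\delta_\zeta\le d(2g-1)-\bigl(k(S')-k(S)\bigr)\sum_{\zeta\in J}\Bigl(n_\zeta-\frac dp\Bigr).$$
The proposition follows. ∎

## 4. The region between the two Seifert surfaces

Fix $p,m,\ell,g$ as in Theorem B. We construct a handlebody $W$ with an action of $\mathbb Z/p$, together with an invariant curve that divides $\partial W$ into the two required surfaces.

### 4.1 The basic block

Let $B\subset\mathbb R^3$ be the unit ball, and let $u_1,v_1,\dots,u_p,v_p$ be equally spaced points in this cyclic order on its equator. Indices are taken modulo $p$. Define:

- $a_i$, the oriented chord from $u_i$ to $v_i$;
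- $D_i\subset\partial B$, a thin disc neighborhood of the short equatorial arc from $v_i$ to $u_{i+1}$;
- $P=\partial B\setminus\bigcup_i\operatorname{int}D_i$, a sphere with $p$ holes.

We call the $D_i$ the *marked discs*. Each contains two chord endpoints, of opposite signs.

Let $\tilde B\to B$ be the $p$-fold cyclic cover branched over the chords in which every oriented meridian maps to $1\in\mathbb Z/p$. Each $\partial D_i$ maps to $0$. So the preimage $\tilde P$ of $P$ consists of $p$ copies $P_j$ of $P$, indexed by $j\in\mathbb Z/p$.

**Lemma 2.** *$\tilde B$ is a handlebody. It carries a rank one unitary local system $L$ with $H_*(\tilde B,\tilde P;L)=0$.*

*Proof.* Cut $B$ along $p$ flat vertical discs, one parallel to each chord and slightly nearer the center. This produces a central ball and $p$ caps, and the $i$-th cap contains $a_i$ as a trivial arc.

The central ball lifts to $p$ balls $o_j$. The preimage of the $i$-th cap is a single ball $x_i$, which meets each $o_j$ in one disc. Thus $\tilde B$ is a handlebody whose spine is the complete bipartite graph $\Gamma$ on the vertices $x_i$ and $o_j$.

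The surface $P$ deformation retracts to the union of $p$ half great circles from the north pole to the south pole, the $i$-th passing midway between $u_i$ and $v_i$. This path leaves the central ball, goes once around $a_i$, and returns. By rotational symmetry, the direction of linking is the same for every $i$.

With suitable indexing, the lift of this path that starts in $o_j$ therefore passes through $x_i$ and ends in $o_{j+1}$. So, up to homotopy, $P_j\subset\tilde B$ is the inclusion of the subgraph $\Gamma_j$ spanned by $o_j,o_{j+1},x_1,\dots,x_p$.

Let $\omega$ be a primitive $p$-th root of unity. Define $L$ by declaring that the edge joining $o_j$ to $x_i$ has twisted boundary $x_i-\omega^{ij}o_j$. The linear forms
$$f_j(z_1,\dots,z_p)=\sum_i\omega^{ij}z_i\qquad(j\in\mathbb Z/p)$$
are a basis of the dual of $\mathbb C^p$. A 1-chain on $\Gamma$ is a tuple $(c_j)$, where $c_j\in\mathbb C^p$ lists the coefficients of the edges at $o_j$. It is a cycle exactly when $\sum_jc_j=0$ and $f_j(c_j)=0$ for every $j$.

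The cycles on $\Gamma_j$ are thus given by
$$c_j=y_j,\qquad c_{j+1}=-y_j,\qquad y_j\in\ker f_j\cap\ker f_{j+1}.$$
They form a space of dimension $p-2=-\chi(\Gamma_j)$, so $H_0(\Gamma_j;L)=0$. It follows that $H_0(\Gamma;L)=0$, and hence $\dim H_1(\Gamma;L)=-\chi(\Gamma)=p(p-2)$.

The map $\bigoplus_jH_1(\Gamma_j;L)\to H_1(\Gamma;L)$ sends $(y_j)$ to $(y_j-y_{j-1})$. For an element of its kernel, all the $y_j$ equal a single vector. That vector is killed by every $f_j$, so it is zero. The map is therefore injective, and it is an isomorphism because the dimensions agree. ∎

### 4.2 Assembling the blocks

Let $B_1,\dots,B_m$ be copies of $B$, with their chords and marked discs. Let $B_0=D_0\times[0,1]$, where $D_0$ is a disc, and mark the disc $D_0\times1$. Place $\ell$ vertical arcs in $B_0$, oriented so that their algebraic intersection number with $D_0$ is $1$ or $2$.

For each of the $mp$ marked discs of $B_1,\dots,B_m$, attach an orientable 1-handle with one foot centered on the boundary of that disc and the other centered on $\partial D_0\times1$. Join the two marked discs by a band running along the side of the handle.

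The result is a handlebody $V$ of genus $m(p-1)$, containing a family $a$ of oriented arcs. The marked discs and the bands form a single disc $D\subset\partial V$, which contains $\ell+2mp$ endpoints of $a$. The complementary surface $Q=\partial V\setminus\operatorname{int}D$ has genus $m(p-1)$ and contains $\ell$ endpoints.

Let $W\to V$ be any $p$-fold cyclic cover branched over $a$ in which every oriented meridian maps to $1$. Let $\tau$ generate its deck group. The manifold $W$ is connected and is a union of handlebodies along discs, so it is a handlebody. Put $\Sigma=\partial W$, and let $K_0,R_0,R_0'$ be the preimages of $\partial D,Q,D$ respectively.

The curve $\partial D$ maps to $\pm1$ or $\pm2$ in $\mathbb Z/p$. Hence $K_0$ is connected, and so are $R_0$ and $R_0'$. By the Riemann–Hurwitz formula,
$$-\chi(R_0)=p\bigl(2m(p-1)-1\bigr)+(p-1)\ell,\qquad-\chi(R_0')=-p+(p-1)(\ell+2mp).$$
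Both numbers equal $2g-1$. Thus $R_0$ and $R_0'$ both have genus $g$, and they contain $\ell$ and $\ell+2mp$ fixed points of $\tau$ respectively.

The next lemma is an instance of the principle that twisted homology products are taut [FK2].

**Lemma 3.** *Every connected properly embedded surface $F\subset W$ with $\partial F=K_0$ has genus at least $g$.*

*Proof.* Let $L$ be a unitary local system on $W$ that is trivial over $B_0$ and is given by Lemma 2 over $B_1,\dots,B_m$. Such a system exists because the preimages of these balls are joined only by 1-handles.

The preimage of $B_0$, the lifted handles, and their feet each deformation retract to their intersection with $R_0$. Lemma 2 and the Mayer–Vietoris sequence therefore give $H_*(W,R_0;L)=0$. The dual of $L$ is its complex conjugate, so Poincaré duality also gives $H_*(W,R_0';L)=0$.

Since $H_2(W;\mathbb Z)=0$, the surface $F$ separates $W$ into two pieces, one containing $R_0$ and the other $R_0'$. The twisted first homology of each piece maps onto $H_1(W;L)$. By the Mayer–Vietoris sequence, so does $H_1(F;L)$. Therefore
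$$2\,g(F)\ge\dim H_1(F;L)\ge\dim H_1(W;L)=\dim H_1(R_0;L)\ge2g-1 .$$
Hence $g(F)\ge g$. ∎

**Lemma 4.** *There is a homeomorphism $h$ of $W$ that commutes with $\tau$ and restricts to a pseudo-Anosov mapping class of $\Sigma$.*

*Proof.* Regard $\partial V\setminus a$ as a punctured surface. Its genus is at least two. A *disc curve* is an essential curve in it that bounds a disc in $V\setminus a$.

The twist of $V$ along such a disc lifts to the product of the twists of $W$ along the $p$ lifts of the disc, and this lift commutes with $\tau$. Moreover, a pseudo-Anosov class of $\partial V\setminus a$ lifts to a pseudo-Anosov class of the closed surface $\Sigma$, because the cover is branched at every puncture. So it suffices to find a pseudo-Anosov class in the group generated by twists about disc curves.

This group is infinite. By (F6), it is enough to show that every essential non-peripheral curve $c$ intersects some disc curve essentially.

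Suppose that $c$ does not. Among the belt circles of the handles, choose a nonseparating disc curve $b$ that is not isotopic to $c$. Then $c$ is essential and non-peripheral in the connected surface obtained by cutting along $b$. Some arc joining the two sides of $b$ therefore meets $c$ essentially: take any such arc and apply a high power of a pseudo-Anosov map of the cut surface. Close this arc up to a curve $b'$ that meets $b$ once and meets $c$ essentially.

A regular neighborhood of $b\cup b'$ is a one-holed torus. Its boundary is a disc curve, because it bounds the band sum along $b'$ of two copies of the disc bounded by $b$. Thus $c$ can be made disjoint from both this boundary and $b$. Since $c$ is not isotopic to $b$, it can be moved out of the one-holed torus. This contradicts the choice of $b'$. ∎

Put
$$K_j=h^j(K_0),\qquad R_j=h^j(R_0),\qquad R_j'=h^j(R_0').$$
All three are $\tau$-invariant. The genera, the numbers of fixed points, and Lemma 3 carry over to every $j$.

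## 5. An equivariant embedding in $S^3$

**Proposition 5.** *For a suitable choice of the cover $W\to V$, the handlebody $W$ embeds in $S^3$ so that $\tau$ extends to a rotation and $E=S^3\setminus\operatorname{int}W$ is simple.*

*Proof.* Let $\bar A\subset S^3$ be an oriented unknot. The arcs in each $B_i$ form a trivial tangle. Any two oriented trivial tangles with the same number of arcs are equivalent by an orientation-preserving homeomorphism. We can therefore embed $B_0,\dots,B_m$ disjointly in $S^3$, preserving orientation, so that $\bar A\cap B_i$ is the given family of oriented arcs. For instance, take regular neighborhoods of trees connecting short subarcs of $\bar A$.

In the exterior of $\bar A\cup B_0\cup\dots\cup B_m$, choose arcs with the prescribed endpoints to serve as cores of the $mp$ handles. By (F2) we may choose them with simple exterior. Thickening them embeds $V$ in $S^3$ so that $V\cap\bar A=a$ and the exterior $N$ of $V\cup\bar A$ is simple.

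The surface $\partial N$ is connected and has genus at least two. It consists of $\partial V$ with small discs removed, together with *tubes* around the arcs of $\bar A\setminus V$. The core of a tube is a meridian of $\bar A$, so it is nonzero in $H_1(N)$.

The $p$-fold cyclic cover of $S^3$ branched over $\bar A$ is $S^3$, and its deck group is generated by a rotation $\tau$ with axis $A$. Let $W$ be the preimage of $V$. We check that $E$ is simple.

*$E$ is irreducible.* A sphere in $E$ bounds a ball on the side away from the connected set $W$.

*$E$ is $\partial$-irreducible.* Otherwise, let $\Omega$ be a compressing disc as in (F3).

If $\Omega$ is disjoint from its translates, it misses $A$ and projects to a disc in $N$. The boundary of that disc bounds a disc in $\partial N$, which cannot contain a tube. The latter disc lifts to a disc in $\Sigma$ bounded by $\partial\Omega$, a contradiction.

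If $\Omega$ is invariant, then $\tau$ rotates it about one fixed point. It projects to an incompressible annulus in $N$ that joins a curve $c\subset\partial V$ to the core of a tube. This annulus is $\partial$-parallel, so $c$ bounds a disc in $\partial V$ containing exactly one point of $\bar A$. The preimage of that disc is a disc in $\Sigma$ bounded by $\partial\Omega$, again a contradiction.

*$E$ has no essential annulus or torus.* Otherwise its characteristic submanifold is nonempty, and by (F3) we may take it invariant.

The manifold $E$ has connected boundary of genus at least two and contains no closed nonorientable surface. So $E$ is neither Seifert fibered nor an $I$-bundle over a closed surface. The frontier of the characteristic submanifold is therefore a nonempty invariant family of disjoint essential annuli and tori. Let $F$ be one of them, and let $\bar F$ be its image in the quotient.

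Suppose $F$ meets $A$ in $k>0$ points. Then $F$ is invariant, and the Riemann–Hurwitz formula gives
$$p\,\chi(\bar F)=(p-1)k>0.$$
If $F$ is an annulus, then $\bar F$ has two boundary circles because $p$ is odd, and this is impossible. If $F$ is a torus, then $\bar F$ is a sphere and $p=k=3$. This is also impossible, since a closed surface in $S^3$ meets the circle $A$ in an even number of points.

So $F$ misses $A$, and $\bar F$ is an embedded annulus or torus in $N$. It is incompressible, because a compressing disc would lift. Hence it is $\partial$-parallel. As $\partial N$ is not a torus, $\bar F$ is an annulus parallel to an annulus $Z\subset\partial N$.

If $Z$ contains a tube, then the core of $F$ is homotopic to a meridian of $A$, and so is null-homotopic in $E$. If $Z$ contains no tube, then the parallelism lifts, and $F$ is $\partial$-parallel in $E$. Both conclusions contradict the fact that $F$ is essential. ∎

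We now have $S^3=W\cup_\Sigma E$. Each $K_j\subset\Sigma$ is a $\tau$-invariant knot with invariant Seifert surfaces $R_j$ and $R_j'$.

## 6. Genus and hyperbolicity

We first rule out surfaces of small genus in $E$. The method, which compares boundary compressions with distance in the curve graph, is familiar from [Ha] and [Li].

**Lemma 6.** *For all large $j$, every connected properly embedded surface in $E$ with boundary $K_j$ has genus at least $g$.*

*Proof.* Consider the connected incompressible, $\partial$-incompressible surfaces in $E$ with $-2g\le\chi<0$. Let $\mathcal C$ be the set of isotopy classes of their boundary curves. It is finite by (F4).

*Claim.* Let $F\subset E$ be connected, incompressible and not $\partial$-parallel, with $\partial F\ne\emptyset$ and $\chi(F)\ge-2g$. Then every component of $\partial F$ is within distance $|\chi(F)|$ of an element of $\mathcal C$ in the curve graph of $\Sigma$.

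Since $E$ is simple, $\chi(F)<0$. We use induction on $|\chi(F)|$. If $F$ is $\partial$-incompressible, its boundary curves lie in $\mathcal C$. Otherwise a boundary compression gives an incompressible surface $F'$ with no disc components and $\chi(F')=\chi(F)+1$. The curves of $\partial F'$ are essential and can be made disjoint from $\partial F$.

Suppose that every component of $F'$ is $\partial$-parallel. Then $F'$ can be isotoped into a collar of $\Sigma$. So can $F$, which is recovered from $F'$ by attaching a band near $\Sigma$. By (F5), $F$ is then $\partial$-parallel, a contradiction. Thus some component of $F'$ is not $\partial$-parallel. Applying the induction hypothesis to that component proves the claim.

Now suppose that $K_j$ bounds a surface of genus less than $g$ in $E$. One of least genus is incompressible. It is not $\partial$-parallel, because both sides of $K_j$ in $\Sigma$ have genus $g$. By the claim, $K_j=h^j(K_0)$ is within distance $2g$ of an element of the finite set $\mathcal C$. By (F6), this happens for only finitely many $j$. ∎

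Fix $j$ large enough for Lemma 6, and write $K,R,R'$ for $K_j,R_j,R_j'$. We regard $R$ and $R'$ as disjoint surfaces in the exterior $X$ of $K$. They cut $X$ into a copy of $W$ and a copy of $E$. By Lemmas 3 and 6, neither surface compresses into either piece, so both are incompressible in $X$.

**Lemma 7.** *$K$ has genus $g$.*

*Proof.* The lifts of $R$ and $R'$, which we call *walls*, cut $\tilde X$ into a linearly ordered sequence of pieces. These are alternately copies of $W$ and $E$.

Consider the compact connected surfaces $F\subset\tilde X$, transverse to the walls, whose boundary is a single essential circle of $\partial\tilde X$ disjoint from the walls. Every Seifert surface lifts to such a surface after isotopy. Each such $F$ separates the two ends of $\tilde X$, because $H_2(\tilde X;\mathbb Z)=0$.

Choose $F$ to minimize first its genus, then the number of pieces it meets, and then the number of its intersection curves with the walls. It suffices to prove that $g(F)\ge g$. By minimality, $F$ is incompressible. The usual innermost disc argument then shows that no intersection curve bounds a disc in $F$ or in a wall.

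If $F$ lies in one piece, then $g(F)\ge g$ by Lemmas 3 and 6. Suppose it does not. Let $Y$ be the highest piece that $F$ meets, and let $S$ be the wall at the bottom of $Y$. Let $U_F$ and $U_S$ be the regions of $\tilde X$ above $F$ and above $S$.

The frontiers of $U_F\cap U_S$ and $U_F\cup U_S$ are surfaces with one boundary circle each, and their Euler characteristics add up to $\chi(F)+\chi(S)$. They have no sphere components, since no component of $F\setminus S$ or $S\setminus F$ is a disc. Discard their closed components, and call the results $F_+$ and $F_-$ respectively. Then
$$g(F_+)+g(F_-)\le g(F)+g .$$

After a small push upward, $F_+$ lies in $Y$, so $g(F_+)\ge g$. Hence $g(F_-)\le g(F)$. After a small push downward, $F_-$ meets fewer pieces than $F$. This contradicts the choice of $F$. ∎

**Lemma 8.** *$K$ is hyperbolic.*

*Proof.* Proposition 1, applied to the trivial one-dimensional representation, shows that the Alexander polynomial of $K$ has degree less than $2g$. By Lemma 7, $K$ is nontrivial and is not a torus knot. By (F7), it remains to show that every incompressible torus $T\subset X$ is $\partial$-parallel.

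Isotope $T$ to meet $R\cup R'$ minimally. Neither $W$ nor $E$ contains an incompressible torus. So $T$ is cut into incompressible annuli that lie alternately in $E$ and $W$.

Each annulus in $E$ is parallel to an annulus in $\Sigma$. That annulus must contain $K$, since otherwise we could reduce the intersection. Hence all the curves of $T\cap\Sigma$ are parallel to $K$ in $\Sigma$.

Let $F$ be one of the annuli in $W$. Its boundary bounds an annulus $Z\subset\Sigma$, and the torus $F\cup Z$ bounds a region $U\subset W$. Since $F$ is incompressible, $U$ is irreducible and $\pi_1U$ injects into the free group $\pi_1W$. So $U$ is a solid torus.

Write the core of $Z$ as $x\mu+y\lambda$, where $\mu,\lambda$ are the meridian and preferred longitude of $U\subset S^3$. The two components of $\partial Z$ have linking number $\pm xy$. This number is zero, because one component bounds a subsurface of $\Sigma$ that misses the other. Also $y\ne0$, because $F$ is incompressible. Hence $x=0$ and $y=\pm1$, so $F$ is parallel to $Z$. By minimality, $Z$ contains $K$.

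Thus every annulus of $T$ is parallel to an annulus in $\Sigma$ with core $K$. Pushing all of them close to $\Sigma$ moves $T$, within the complement of $K$, into a tubular neighborhood of $K$. An incompressible torus there is parallel to $\partial X$. ∎

## 7. Proofs of Theorems A and B and Corollary C

*Proof of Theorem B.* For all large $j$, the knot $K_j$ is hyperbolic of genus $g$ by Lemmas 7 and 8. The surfaces $R_j$ and $R_j'$ give property (1). Proposition 1, with $k(R_j')-k(R_j)=2mp$, gives property (2).

Suppose that infinitely many of the $K_j$ were the same knot. By (F4), the exterior of that knot contains only finitely many isotopy classes of surfaces $R_j\cup R_j'$. Then infinitely many of the pairs $(E,K_j)$ would be homeomorphic. But $E$ has finite mapping class group by (F4), while the curves $K_j$ are pairwise non-isotopic in $\Sigma$. This contradiction shows that the $K_j$ represent infinitely many knots. ∎

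**Lemma 9.** *For these knots, every character on $X_0$ is $\tau$-invariant.*

*Proof.* Since $\tau$ preserves orientation, Mostow–Prasad rigidity shows that it preserves the holonomy up to conjugacy in $PSL_2(\mathbb C)$. The two lifts to $SL_2(\mathbb C)$ are distinguished by the trace $\pm2$ of a meridian, and $\tau$ preserves the conjugacy class of the meridian. So $\tau$ fixes the character $\chi_0$ of $\rho_0$.

The action of $\tau$ on the character variety preserves the meridional trace, which is a local coordinate at $\chi_0$ by (F7). Thus $\tau$ acts as the identity near $\chi_0$, and hence on all of the irreducible curve $X_0$. ∎

*Proof of Theorem A.* Apply Theorem B with $p=3$, $m=\lfloor g/6\rfloor$ and $\ell=g-6m+1$. By Lemma 9, property (2) applies to every character on $X_0$, with $d=r=2$. It gives $\deg\Delta_{K,\rho}\le4g-2-4m$. ∎

*Proof of Corollary C.* Apply Theorem B with an odd prime $p>n$ and the given $m$. By Lemma 9, the irreducible representations $\rho_0$ and $\rho_0\circ\tau_*$ are conjugate in $SL_2(\mathbb C)$. So $f\circ\rho_0$ has $\tau$-invariant character. Here $r=d$, and $2m\,d(p-d)\ge2md$. ∎

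## 8. Proof of Theorem D

We use the fact that noncentral elements of $SL_2(\mathbb C)$ have abelian centralizers. Motegi [Mot] used the same fact to restrict the representations of graph manifolds.

Let $F_0$ be a pair of pants with boundary loops satisfying $c_1c_2c_3=1$. Let $F_1$ and $F_2$ have genus five and one boundary circle, and let $F_3$ have genus five and two boundary circles. Put $M_i=F_i\times S^1$, and let $s_i$ be its circle fiber.

For $i=1,2,3$, glue a boundary torus of $M_i$ to $T_i=c_i\times S^1\subset\partial M_0$. Choose the gluing so that $s_i$ is identified with $c_i$, and a boundary circle of $F_i$ is identified with $s_0$.

The result $M$ is orientable and irreducible, and its boundary is one incompressible torus. Divide $\partial M$ into two essential annuli $R_\pm$. They are incompressible and have Euler characteristic zero, so $(M,R_+,R_-)$ is taut.

Let $\alpha\colon\pi_1M\to SL_2(\mathbb C)$ be any representation, with local system $\mathcal V$.

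*Claim.* For some $i\in\{0,1,2,3\}$, the restriction $H^1(M_i;\mathcal V)\to H^1(\partial M_i;\mathcal V)$ is not injective.

First, suppose $\alpha(s_i)$ has a nonzero fixed subspace $U\subset\mathbb C^2$. Then the inflation map $H^1(F_i;U)\to H^1(M_i;\mathcal V)$ is injective, so
$$\dim H^1(M_i;\mathcal V)\ge-\chi(F_i).\tag{2}$$

*Case 1: $\operatorname{tr}\alpha(s_i)=2$ for some $i\in\{1,2,3\}$.* By (2), $\dim H^1(M_i;\mathcal V)\ge9$. The boundary of $M_i$ consists of at most two tori, so $\dim H^1(\partial M_i;\mathcal V)\le8$. The claim follows.

*Case 2: $\operatorname{tr}\alpha(s_i)\ne2$ for $i=1,2,3$.* Each $\alpha(s_i)-I$ is invertible, so $H^*(T_i;\mathcal V)=0$. Thus $H^1(\partial M_0;\mathcal V)=0$.

None of the $\alpha(c_i)$ equals $I$. Since $c_1c_2c_3=1$, the matrices $\alpha(c_1)$ and $\alpha(c_2)$ cannot both equal $-I$. So one of them is noncentral, say $\alpha(c_1)=\alpha(s_1)$. As $s_1$ is central in $\pi_1M_1$, the group $\alpha(\pi_1M_1)$ is abelian.

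The loop $s_0=\partial F_1$ is a product of commutators in $\pi_1M_1$, so $\alpha(s_0)=I$. By (2), $H^1(M_0;\mathcal V)\ne0$. This proves the claim.

Take a nonzero class in the kernel given by the claim. Lift it to $H^1(M_i,\partial M_i;\mathcal V)$ and extend it by zero. The result is a nonzero class in $H^1(M;\mathcal V)$ that vanishes on $\partial M$. So $H^1(M;\mathcal V)\to H^1(R_-;\mathcal V)$ is not injective. Since $\mathcal V$ is self-dual, $H_1(R_-;\mathcal V)\to H_1(M;\mathcal V)$ is not surjective. Hence $M$ is not an $\alpha$-homology product. ∎
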